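\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MC}[1]{\mathcal{#1}}
\newcommand{\om}[1]{\operatorname{#1}}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ra}{\rightarrow}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ip}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{The Homological Atiyah--Jones Conjecture for the Binary Polyhedral Spaces and the ALE Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

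\begin{abstract}
We prove that the moduli spaces of instantons on the cylinder over a binary polyhedral space, and on every ALE space, have the integral homology of the ambient space of all connections in a range of degrees growing linearly with the charge. This holds for the unitary groups of every rank $r\geq 2$ and for all limiting flat connections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Instanton Floer homology is built from a small part of the available geometry. Any two flat connections $\alpha,\beta$ over a $3$-manifold $Y$ are joined by an infinite sequence of framed moduli spaces $\wt{\MC{M}}_z(\alpha,\beta)$, one for each relative homotopy class $z$, but the equivariant Floer complex of Miller Eismeier \cite{Miller19} uses only those of lowest dimension. For the binary polyhedral spaces $Y_\Gamma=S^3/\Gamma$, with $\Gamma\subset\om{SU}(2)$ finite, these were described by Austin \cite{Austin95}, following Kronheimer. They are the geometric input to Helle's calculation of the equivariant Floer groups \cite{Helle22}. In this paper we study the topology of the rest of the sequence.

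The moduli space lies in the configuration space of all connections with the same limits,
\begin{equation}\label{Intro-Inclusion}
\wt{\MC{M}}_z(\alpha,\beta)\subset \wt{\MC{B}}_z(\alpha,\beta),
\end{equation}
and the latter is a space of paths. If the Chern--Simons functional is a good Morse function, then its long flow lines should approximate all paths. For $Y=S^3$ this is the conjecture of Atiyah and Jones \cite{AJ78}. We prove it in homology for all binary polyhedral spaces. For the trivial $\om{SU}(2)$-bundle the result (Theorem \ref{Floer-Theorem}) is that \eqref{Intro-Inclusion} induces isomorphisms
\[ H_i(\wt{\MC{M}}_z(\alpha,\beta);\Z)\cong H_i(\wt{\MC{B}}_z(\alpha,\beta);\Z)\quad\mbox{ for }\quad i\leq \tfrac18\om{gr}_z(\alpha,\beta)-C, \]
where $\om{gr}_z$ is the relative grading and $C$ depends only on $\Gamma$. In particular, the end-point map $\wt{\MC{M}}_z(\alpha,\beta)\ra\alpha\times\beta$ is an isomorphism on rational homology in this range.

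The cylinder $\R\times Y_\Gamma$ is conformal to the smooth part of the orbifold $\C^2/\Gamma$, and our argument applies equally to the ALE spaces, the complete hyper-K\"ahler $4$-manifolds asymptotic to this orbifold. It also applies in every rank. The main result, Theorem \ref{Main-Theorem}, may be summarized as follows. \emph{Let $X$ be $\C^2/\Gamma$ or an ALE space and let $r\geq2$. For any flat connection at infinity, the inclusion of the moduli space of framed $\om{U}(r)$-instantons of charge $k$ on $X$ into the space of all framed connections modulo gauge is an isomorphism on $H_i(-;\Z)$ for $i\leq k-C$, with $C$ independent of $k$.} On an ALE space with $r\geq3$ the same is true for the homotopy groups (Corollary \ref{Homotopy-Corollary}).

The conjecture has a long history. Taubes \cite{Taubes89} proved a version in the limit $k\to\infty$ for closed $4$-manifolds. Boyer, Hurtubise, Mann and Milgram \cite{BHMM93} settled the case of $\om{SU}(2)$ on $S^4$. Other classical groups on $S^4$ were treated by Kirwan \cite{Kirwan94} and Tian \cite{Tian96}, ruled surfaces by Hurtubise and Milgram \cite{HM95}, and rational surfaces by Gasparim \cite{Gasparim08}; see \cite{BGR21} for a survey. The method of \cite{BHMM93,HM95} describes a bundle by its jumping lines in a ruling. This may well adapt to cyclic $\Gamma$, but a non-abelian $\Gamma$ preserves no family of parallel lines in $\C^2$. We know of no earlier proof for these groups, or for the corresponding ALE spaces.

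Our proof uses no ruling and no gluing of instantons. The moduli space $M$ is the locus of locally free sheaves in a Nakajima quiver variety $N$ of framed torsion-free sheaves. We first show, using the theorem of McGerty and Nevins \cite{MN18}, that $N$ approximates a classifying space for $K$-theory. The configuration space also maps to this classifying space, and the task is to show that removing the singular sheaves from $N$ accounts exactly for the difference. The main step treats finitely many points of $X$. We prove that prescribing the germ of the sheaf at these points has the effect on homology that homotopy theory predicts, whatever germ is prescribed. The proof is an induction: a singular germ is traded for a free one by passing to the double dual, and the free germ is controlled by the singular ones in lower degree. The last step lets the points move. Here we use Vassiliev's simplicial resolution of a discriminant \cite{Vassiliev92}, and approximation by real polynomials as in Mostovoy \cite{Mostovoy06} and Aumonier \cite{Aumonier21}. Das and Tosteson \cite{DT24} compare algebraic and continuous mapping spaces in a related way.

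We do not prove the homotopy form of the conjecture in rank two, where fundamental groups intervene, and we do not make the constant $C$ explicit.

\subsection{Organization of Paper}
Section 2 fixes conventions and states the results we use on quiver varieties. In Section 3 we introduce jets of sheaves and determine the homology of the quiver varieties in a stable range. Section 4 contains the induction described above. In Section 5 we resolve the discriminant and compare its complement with the configuration space. The main theorem and its consequences for the binary polyhedral spaces are deduced in Section 6.

\section{Instantons and Quiver Varieties}
This section collects the background material and introduces the map to $K$-theory on which all our comparisons are based.

\subsection{Conventions}
Homology has integer coefficients unless otherwise stated. A map is \emph{$n$-acyclic} if its relative homology vanishes in all degrees $i\leq n$. We allow any real $n$, the condition being empty for $n<0$. The following facts come from the exact sequence of a triple and the relative Serre spectral sequence.

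\begin{lemma}\label{Acyclic-Lemma}
\begin{enumerate}[label=(\alph*)]
\item If $g$ is $(n+1)$-acyclic, then $f$ is $n$-acyclic if and only if $g\circ f$ is.
\item A map of fibrations is $n$-acyclic if it is so on the bases and on the fibers, and the target base is simply connected.
\item If a connected Lie group $G$ acts freely and properly on a pair $Z\subset Z'$, then $Z\ra Z'$ is $n$-acyclic if and only if $Z/G\ra Z'/G$ is.
\item A pair of fiber bundles with connected base and connected structure group has $n$-acyclic inclusion if and only if the pair of fibers does.
\end{enumerate}
\end{lemma}

Fix a nontrivial finite subgroup $\Gamma\subset\om{SU}(2)$. Let $Q$ be the canonical representation, $R$ the regular representation and $\rho_0,\dots,\rho_l$ the irreducible representations. We write $V=\bigoplus_iV_i\otimes\rho_i$ and $v_i=\dim V_i$, and let $\ip{\cdot,\cdot}$ be the usual inner product on $R(\Gamma)$. Put $\lambda=2-Q$. By the McKay correspondence, $\ip{U,\lambda U'}$ is an affine Cartan form. It is therefore positive semi-definite with radical $\Z R$. The image of $\lambda$ consists of the virtual representations of dimension zero with trivial determinant.

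\subsection{The ADHM Description}
Let $X$ be either the orbifold $\C^2/\Gamma$ or one of Kronheimer's ALE spaces asymptotic to it. Let $X^+=X\cup\{\infty\}$, where $\infty$ is an orbifold point with group $\Gamma$, and let $\ovl X=X\cup\ell_\infty$ be the complex orbifold compactification. Bundles, sheaves and $K$-theory are understood in the orbifold sense. Each representation $V$ determines a tautological bundle $\ul V$ on $X$, which extends to $\ovl X$, and to $X^+$ with fiber $V$ at $\infty$.

There is a tautological Koszul map $D_0\colon\ul V\oplus\ul V\ra\ul{V\otimes Q}$. It is invertible outside a compact set, and its inverse tends to zero at infinity. Thus $\sigma_i=2[\ul{\rho}_i]-[\ul{\rho_i\otimes Q}]$ is a class in $K^0_c(X)$. The $\sigma_i$ form a basis of this group, and $K^1_c(X)=0$. This is Bott periodicity for $\C^2/\Gamma$, and the geometric McKay correspondence \cite{GSV83,KN90} for an ALE space. We use this basis to identify $K^0_c(X)$ with $R(\Gamma)$. The class of a smooth point is then $R$.

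For representations $V$ and $W\neq0$ put
\[ d(V,W)=2\ip{V,W}-\ip{V,\lambda V}. \]
We use the following results. Parts (a) and (b) are the ADHM construction; see \cite{Donaldson84} and \cite[Chapter~2]{Nakajima99} for $\C^2$, from which the case of $\C^2/\Gamma$ follows by taking $\Gamma$-invariants, and \cite{KN90,Nakajima07} for the ALE spaces. Parts (c) and (d) are due to Nakajima \cite{Nakajima94,Nakajima98}, the last assertion in (d) using \cite[Proposition~12.5]{Kac90}. Part (e) is the theorem of McGerty and Nevins \cite{MN18}.

\begin{theorem}\label{ADHM-Theorem}
\begin{enumerate}[label=(\alph*)]
\item The torsion-free sheaves $E$ on $\ovl X$ framed by $\ul W$ along $\ell_\infty$, with $[E]-[\ul W]=-V$, have a fine moduli space $N(V,W)$. It is a quiver variety, and it is empty or smooth of complex dimension $d(V,W)$. It is the free quotient of a real algebraic manifold of ADHM data by $\om{U}(V)^\Gamma$, so the $V_i$ define tautological bundles on it. Over $X$ the sheaf $E$ is the cohomology of a monad
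\[ \ul V\xrightarrow{\ a\ }\ul{V\otimes Q\oplus W}\xrightarrow{\ b\ }\ul V \]
with $b$ surjective. The map $(a,b^*)$ is the sum of $D_0$ and a bounded term that is linear in the ADHM data.
\item The open subset $M(V,W)$ of locally free sheaves is the moduli space of framed instantons on $X$ of this topological type, with holonomy $W$ at infinity.
\item Up to diffeomorphism, $N(V,W)$ with its tautological bundles is independent of the choice of $X$.
\item Let $X=\C^2/\Gamma$. The $\Gamma$-equivariant quotients of $W\otimes\C[[x,y]]$ that are isomorphic to $V$ as representations form a Lagrangian subvariety $L(V,W)\subset N(V,W)$, whose inclusion is a homotopy equivalence. If $W-\lambda V$ is an actual representation, then $N(V,W)$ is nonempty.
\item The Chern classes of the tautological bundles generate the ring $H^*(N(V,W);\Z)$.
\end{enumerate}
\end{theorem}

From now on $W$ is fixed, of dimension $r\geq2$, and we drop it from the notation. For $X=\C^2/\Gamma$ the fiber at the origin of a bundle in $M(V)$ is $W-\lambda V$.

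\begin{definition}\label{Admissible-Def}
If $X=\C^2/\Gamma$, a class $V\in R(\Gamma)$ is \emph{admissible} if $W-\lambda V$ is an actual representation. If $X$ is an ALE space, we fix a coset of $\Z R$ in $R(\Gamma)$, which amounts to fixing the first Chern class, and call its elements admissible. The \emph{charge} of $V$ is $\kappa(V)=d(V)/2r$.
\end{definition}

In both cases the admissible classes form finitely many cosets of $\Z R$. Since $\kappa(V+R)=\kappa(V)+1$, the charge differs from the instanton number by a bounded amount, and
\begin{equation}\label{Multiplicity-Eq}
v_i=\kappa(V)\dim\rho_i+O(1).
\end{equation}
Here and below, constants depend only on $\Gamma$, $W$ and the chosen coset. If $V$ is not an actual representation, $N(V)$ is understood to be empty.

\subsection{Configuration Spaces and \texorpdfstring{$K$}{K}-Theory}
Let $B(V)$ be the space of all connections on the orbifold bundle over $X^+$ underlying the instantons in $M(V)$, modulo the gauge transformations that equal the identity at $\infty$. It is a component of the classifying space $\MC B(W)$ of bundles on $X^+$ with fiber $W$ at $\infty$. The inclusion $M(V)\ra B(V)$ classifies the universal framed bundle.

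Let $\MC K$ represent the functor $Z\mapsto K^0(Z\times X^+,Z\times\infty)$. The basis $(\sigma_i)$ identifies $\MC K$ with $\prod_i(\Z\times BU)$. For a finite set $S\subset X$ let $\MC K|_S$ represent $Z\mapsto K^0(Z\times S)$. This is also a product of copies of $\Z\times BU$. Let $\MC K(S)$ be the homotopy fiber of $\MC K\ra\MC K|_S$; it represents $K$-theory relative to $S\cup\infty$. In statements about acyclicity we always replace these spaces by the relevant component. The components of $\MC K$ and $\MC K|_S$ are simply connected.

The universal sheaf $\MC E$ gives a class $[\MC E]-[\ul W]$, and hence a map $N(V)\ra\MC K$. Scaling the bounded term in Theorem \ref{ADHM-Theorem}(a) to zero shows that this class is $-\sum_iV_i\otimes\sigma_i$. Up to an automorphism of $\MC K$, the map therefore classifies the tautological bundles.

\section{Jets and the Homology of the Quiver Varieties}
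We now describe the local behavior of the universal sheaf at a finite set $S\subset X$, and then show that $N(V)$ approximates $\MC K$. Throughout, $V$ is admissible.

\subsection{The Jet Map}\label{Jet-Section}
Put $\MC F_1=\ul V$ and $\MC F_0=\om{Ker}b$. These are vector bundles on $N(V)\times X$, and $\MC E$ is the cokernel of $a\colon\MC F_1\ra\MC F_0$. The sheaf $E$ is locally free at $x$ if and only if $a(x)$ is injective.

Let $\MC O_S$ be the product over $x\in S$ of the power series rings in local uniformizing coordinates, and let $\fm$ be its radical. Modules over $\MC O_S$ and maps between them are equivariant for the local groups. The completions of $\MC F_1$ and $\MC F_0$ along $S$ are isomorphic to fixed free modules $F_1$ and $F_0$. At a smooth point these have ranks $\dim V$ and $\dim V+r$. At the origin of $\C^2/\Gamma$ their fibers are $V$ and $V\oplus\beta$, where $\beta=W-\lambda V$.

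For $q\geq1$ define
\[ J=\om{Hom}(F_1/\fm^q,F_0/\fm^q),\qquad H=\om{Aut}(F_1/\fm^q)\times\om{Aut}(F_0/\fm^q). \]
Let $P\ra N(V)$ be the principal $H$-bundle of frames of $\MC F_1$ and $\MC F_0$ modulo $\fm^q$. Expressing $a$ in a frame gives an $H$-equivariant map
\[ p\colon P\ra J. \]
The jets that are injective modulo $\fm$ form a dense open orbit $J^\circ\subset J$. The group $H$ and all its stabilizers in $J$ are connected, being the groups of units of finite-dimensional algebras.

\begin{lemma}\label{Submersion-Lemma}
The map $p$ is a submersion.
\end{lemma}
\begin{proof}
At a point over $E$, the quotient of $J$ by the tangent space of the orbit is the truncation modulo $\fm^q$ of $\MC Ext^1(E,E)$ along $S$. It thus suffices to show that the Kodaira--Spencer map
\[ T_EN(V)=\om{Ext}^1(E,E(-\ell_\infty))\ra H^0(\MC Ext^1(E,E)) \]
is onto. Its cokernel embeds in $H^2(\MC End(E)(-\ell_\infty))$. Since $\MC End(E)$ has finite colength in $\MC End(E^{\vee\vee})$, this group is Serre dual to $H^0(\MC End(E^{\vee\vee})(-2\ell_\infty))$. The restriction of $E^{\vee\vee}$ to $\ell_\infty$ is flat and $\ell_\infty$ has positive normal bundle. A section therefore vanishes to infinite order along $\ell_\infty$, and is zero.
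\end{proof}

We call $a\in J$ \emph{determined} if the cokernel of its transpose $a^\vee$ has dimension less than $q/2$.

\begin{lemma}\label{Determinacy-Lemma}
Let $a$ be determined and let $\hat a\colon F_1\ra F_0$ be a lift of $a$. Then $\om{Coker}\hat a^\vee=\om{Coker}a^\vee$. Every other lift has the form $(1+u)\hat a$, where $u\in\om{End}(F_0)$ vanishes to order greater than $q/2$ and may be chosen to depend continuously on the lift.
\end{lemma}
\begin{proof}
Let $m<q/2$ be the dimension of $\om{Coker}a^\vee$. Then $\fm^m$ annihilates this module, and by Nakayama's lemma it annihilates $\om{Coker}\hat a^\vee$. This proves the first claim and shows that $\fm^qF_1^\vee\subset\hat a^\vee(\fm^{q-m}F_0^\vee)$. The transpose of the difference of two lifts takes values in $\fm^qF_1^\vee$. We obtain $u^\vee$ by lifting it on generators, using a fixed continuous equivariant linear right inverse of $\hat a^\vee$.
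\end{proof}

A determined jet thus defines a torsion-free module $F=\om{Coker}\hat a$ up to isomorphism. The module $F^{\vee\vee}$ is free, and $F^{\vee\vee}/F$ is the Matlis dual of $\om{Coker}a^\vee$. Let $U=\sum_{x\in S}U_x\in R(\Gamma)$ be the class of $F^{\vee\vee}/F$. At a smooth point $U_x=m_xR$, where $m_x$ is the local length. The class $V-U$ is again admissible: if $S$ contains the orbifold point, then $W-\lambda(V-U)$ is the fiber of $F^{\vee\vee}$ there.

Let $J_U\subset J$ be the locally closed set of determined jets with given local classes $U_x$. In particular, $J_0=J^\circ$.

\begin{lemma}\label{Codimension-Lemma}
Let $J_U$ be nonempty. Put $\delta=\kappa(V)-\kappa(V-U)$, and let $s$ be the number of smooth points $x\in S$ with $U_x\neq0$. Then
\[ \delta\geq s\quad\mbox{ and }\quad\om{codim}_\C J_U\geq r\delta+s. \]
The codimension of the set of undetermined jets tends to infinity with $q$.
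\end{lemma}
\begin{proof}
A jet in $J_U$ determines a quotient of $F_1^\vee$, subject to the linear condition that the composite of $a^\vee$ with the quotient map vanishes. We count parameters at each point.

At a smooth point with $m_x>0$, put $n=\dim V$. The punctual Quot scheme has dimension $nm_x-1$ \cite{EL99}, and the linear condition has codimension $(n+r)m_x$. The point contributes at least $rm_x+1$ to the codimension, and $m_x$ to $\delta$.

At the orbifold point, Theorem \ref{ADHM-Theorem}(d) bounds the dimension of the space of quotients by $\ip{U_x,V}-\frac12\ip{U_x,\lambda U_x}$. The linear condition has codimension $\ip{U_x,V+\beta}$. The point contributes at least
\begin{equation}\label{Origin-Codim}
\ip{U_x,\beta}+\tfrac12\ip{U_x,\lambda U_x}=\tfrac12\bigl(d(V)-d(V-U_x)\bigr)\geq0,
\end{equation}
which is $r$ times its contribution to $\delta$. Summing gives the two inequalities.

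If $a$ is undetermined, then $\om{Coker}a^\vee$ has a quotient of dimension between $q/2-|\Gamma|$ and $q/2$, and the same count applies to this quotient. The resulting bound tends to infinity. Indeed, the first term of \eqref{Origin-Codim} is non-negative and grows along the radical of the second, because $\ip{R,\beta}=r$.
\end{proof}

\subsection{The Stable Homology of the Quiver Varieties}

\begin{proposition}\label{Quiver-Proposition}
There is a constant $C_1$ such that $N(V)\ra\MC K$ is $(\kappa(V)-C_1)$-acyclic for all admissible $V$.
\end{proposition}
\begin{proof}
Put $\Lambda=H^*(\prod_iBU)$. The map $\Lambda\ra H^*(N(V))$ is onto by Theorem \ref{ADHM-Theorem}(e), so it suffices to prove that it is injective in degrees up to $\kappa(V)-O(1)$.

First consider a one-dimensional framing $\chi$ and a class $U$ with $n=\frac12d(U,\chi)\geq0$. A framed torsion-free sheaf of rank one on an ALE space is a line bundle tensored with an ideal sheaf. Hence $N(U,\chi)$ is diffeomorphic to the Hilbert scheme of $n$ points on an ALE space. By G\"ottsche's formula \cite{GS93}, its Poincar\'e polynomial is the coefficient of $z^n$ in
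\[ \prod_{m\geq1}(1-t^{2m-2}z^m)^{-1}(1-t^{2m}z^m)^{-l}. \]
In degrees up to $n$ this agrees with the Poincar\'e series $\prod_{m\geq1}(1-t^{2m})^{-l-1}$ of $\Lambda$. As $\Lambda$ is torsion-free, the surjection $\Lambda\ra H^*(N(U,\chi))$ is an isomorphism in these degrees.

For the general case we may take $X=\C^2/\Gamma$, by Theorem \ref{ADHM-Theorem}(c), and let $V$ range over the given cosets of $\Z R$. Put $\chi=\det W$ and choose a representation $V^0$ with $W-\lambda V^0=\chi\oplus\C^{r-1}$. By Theorem \ref{ADHM-Theorem}(d) and Lemma \ref{Submersion-Lemma}, there is a sheaf $E^0\in N(V^0)$ that is locally free at the origin. Its completion there surjects onto $\chi\otimes\C[[x,y]]$. Put $U=V-V^0$. Sending a quotient $T\in L(U,\chi)$ to the kernel of $E^0\ra T$ defines a map $L(U,\chi)\ra N(V)$. By additivity in $K$-theory, the tautological bundles pull back to the tautological bundles, up to trivial summands. Since $L(U,\chi)\simeq N(U,\chi)$ and $\frac12d(U,\chi)=\kappa(V)+O(1)$, the required injectivity follows from the first case.
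\end{proof}

\section{Sheaves with Prescribed Germs}
The goal of this section is to show that the fibers of the jet map $p\colon P\ra J$ have the homology of its total space in a range. The jet map is not proper, so we begin with a device for comparing fibers and total spaces.

\subsection{Defect Groups}
Let $A\ra N$ be an oriented real vector bundle of rank $e$ over an oriented manifold, and identify $N$ with the image of a section. The Thom class gives a morphism $\Z_N[-e]\ra\Z_A$ in the derived category of sheaves on $A$. Let $\MC C$ be its cone. For a locally compact space $Z$ over $A$ define
\[ \Delta_i(Z)=H_c^{\dim_\R A-i}(Z;\MC C). \]
All spaces to which we apply this will be semi-algebraic. The groups have the following properties.
\begin{enumerate}[label=(D\arabic*)]
\item A closed subset $Z'\subset Z$ gives a long exact sequence
\[ \cdots\ra\Delta_i(Z\setminus Z')\ra\Delta_i(Z)\ra\Delta_i(Z')\ra\Delta_{i-1}(Z\setminus Z')\ra\cdots. \]
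\item If $O\subset A$ is open, then $\Delta_i(O)=H_i(O,O\cap N)$. In particular, $\Delta_*(A)=0$. If $Z\subset A$ is closed, then $\Delta_*(Z)$ is the relative homology of the map of pairs $(N,N\setminus Z)\ra(A,A\setminus Z)$.
\item Suppose that $Z$ maps to a semi-algebraic set of dimension $t$, and that $\Delta_i$ of every fiber vanishes for $i\leq n$. Then $\Delta_i(Z)=0$ for $i\leq n-t$.
\end{enumerate}
The second is Poincar\'e duality, and the third is the Leray spectral sequence with compact supports.

We apply this first to the trivial bundle $P\times J\ra P$ with the section $p$. As $p$ is a submersion, the Thom class restricts on $P\times\{a\}$ to the Thom class of $p^{-1}(a)$. Therefore
\[ \Delta_i(P\times\{a\})=H_{i-2\dim_\C J}(P,p^{-1}(a)). \]
Together with (D3), this proves the following.

\begin{lemma}\label{Stratum-Lemma}
Let $T\subset J$ be locally closed of complex codimension at least $c$. If $p^{-1}(a)\ra P$ is $n$-acyclic for all $a\in T$, then $\Delta_i(P\times T)=0$ for $i\leq n+2c$. In particular, $\Delta_i(P\times T)=0$ for $i<2c$ in all cases.
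\end{lemma}

\subsection{Passing to the Double Dual}
Let $\om{Fr}_S(V)$ be the space of sheaves in $N(V)$ that are locally free at $S$, together with a frame of their fibers at $S$. The frame makes the class of the universal sheaf constant on $S$. It therefore defines a map $\om{Fr}_S(V)\ra\MC K(S)$, well defined up to homotopy and translation in $\MC K(S)$.

\begin{lemma}\label{Double-Dual-Lemma}
There is a constant $C_2$, independent of $S$ and $q$, with the following property. Let $a\in J_U$ and $0\leq n\leq\kappa(V-U)-C_2$. Then $p^{-1}(a)\ra P$ is $n$-acyclic if and only if $\om{Fr}_S(V-U)\ra\MC K(S)$ is $n$-acyclic.
\end{lemma}
\begin{proof}
Put $V'=V-U$. Choose a lift $\hat a$ with cokernel $F$, and split it as
\[ \hat a=a_{\min}\oplus\om{id}_{V''\otimes\MC O_S}, \]
where $a_{\min}\equiv0$ modulo $\fm$ and $V''$ is a representation of the local group at each point of $S$. The source of $a_{\min}$ is dual to the minimal free cover of $\om{Coker}\hat a^\vee$. Hence all multiplicities in $V''$ are at least $n_0=\min_iv'_i$, and $n_0\geq\kappa(V')-O(1)$ by \eqref{Multiplicity-Eq}. The group $G=\om{Aut}(V'')$ embeds diagonally in the stabilizer $H_a$ of $a$. By Lemma \ref{Acyclic-Lemma}(c) we may replace the inclusion in question by $p^{-1}(a)/G\ra P/G$. We analyze the two quotients in turn.

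Over $P/G$, the restrictions of $\MC F_1$ and $\MC F_0$ to $S$ are each identified with the sum of a constant bundle and the same bundle, the one associated with $V''$. So $[\MC F_0]-[\MC F_1]$ is constant on $S$, and we obtain a map $P/G\ra\MC K(S)$ covering $N(V)\ra\MC K$. On fibers it is the map $H/G\ra\Omega(\MC K|_S)$ given by $(g_1,g_0)\mapsto g_0g_1^{-1}$. Up to homotopy, $H/G$ fibers over a product of $2n_0$-connected Stiefel manifolds, and the fiber $\om{Aut}(F_0/\fm)$ maps to a product of stable unitary groups by the standard inclusion. The map on fibers is therefore $2n_0$-connected. We have $\kappa(V)\geq\kappa(V')$ by Lemma \ref{Codimension-Lemma}. If $C_2$ is large enough, Proposition \ref{Quiver-Proposition} and Lemma \ref{Acyclic-Lemma}(b) now show that
\begin{equation}\label{PG-Eq}
P/G\ra\MC K(S)\quad\mbox{ is $(n+1)$-acyclic.}
\end{equation}

Next, $p^{-1}(a)$ is a principal $H_a$-bundle over a smooth subvariety $N_F\subset N(V)$. By Lemma \ref{Determinacy-Lemma} and the uniqueness of minimal presentations, $N_F$ consists of the sheaves whose completion $\hat E$ along $S$ is isomorphic to $F$. Let $Z\ra N_F$ be the space of frames of infinite order in which the presentation equals $\hat a$. By the same lemma this is a principal $\om{Aut}(\hat a)$-bundle, and $\om{Aut}(\hat a)$ and $H_a$ have the same image modulo $\fm$. The kernels of reduction modulo $\fm$ are pro-unipotent, so $Z\ra p^{-1}(a)$ is a $G$-equivariant homotopy equivalence.

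Taking cokernels maps $Z/G$ to the space of pairs $(E,\phi\colon\hat E\cong F)$. The fibers of this map are contractible. Indeed, since $a_{\min}$ is minimal, the kernel of $\om{Aut}(\hat a)\ra\om{Aut}(F)$ is an extension of $G$ by a pro-unipotent group. Finally, a pair $(E,\phi)$ is the same thing as a pair $(E',\phi'\colon\hat E'\cong F^{\vee\vee})$ with $E'\in N(V')$. Here $E'$ is obtained from $E$ by taking the double dual along $S$, and conversely
\[ E=\om{Ker}(E'\ra F^{\vee\vee}/F). \]
Reducing $\phi'$ modulo $\fm$, we obtain a homotopy equivalence $p^{-1}(a)/G\simeq\om{Fr}_S(V')$.

Over $Z/G$ the two universal sheaves fit in an exact sequence
\[ 0\ra\MC E\ra\MC E'\ra F^{\vee\vee}/F\ra0 \]
whose last term is a constant family. Along $S$ it is identified with the constant sequence $0\ra F\ra F^{\vee\vee}\ra F^{\vee\vee}/F\ra0$. The classes of $\MC E$ and $\MC E'$ in $K$-theory relative to $S\cup\infty$ thus differ by a constant. In other words, the composite
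\[ \om{Fr}_S(V')\simeq p^{-1}(a)/G\ra P/G\ra\MC K(S) \]
is the standard map, up to translation. The lemma follows from \eqref{PG-Eq} and Lemma \ref{Acyclic-Lemma}(a).
\end{proof}

\subsection{The Fibers of the Jet Map}

\begin{theorem}\label{Fiber-Theorem}
For all admissible $V$, all finite $S\subset X$, all $q$ and all $a\in J_U$, the inclusion $p^{-1}(a)\ra P$ is $(\kappa(V-U)-C_2)$-acyclic.
\end{theorem}
\begin{proof}
We prove by induction on the integer $n\geq0$ that the inclusion is $n$-acyclic whenever $n\leq\kappa(V-U)-C_2$. Assume this for all smaller integers.

Suppose first that $a\in J^\circ$, so that $n\leq\kappa(V)-C_2$. The homotopy type of the pair $(P,p^{-1}(a))$ is then independent of $q$. We may therefore take $q$ so large that the undetermined jets have codimension greater than $n+1$. Consider a stratum $J_U$ with $U\neq0$, of codimension $c\geq1$. By Lemma \ref{Codimension-Lemma},
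\[ n+1-2c\leq n-c\leq\kappa(V)-C_2-c\leq\kappa(V-U)-C_2. \]
Since also $n+1-2c<n$, the inductive hypothesis shows that the fibers over $J_U$ have $(n+1-2c)$-acyclic inclusion. By Lemma \ref{Stratum-Lemma} we have $\Delta_i(P\times J_U)=0$ for $i\leq n+1$, and the same holds for the set of undetermined jets. Using (D1) and (D2) we get $\Delta_i(P\times(J\setminus J^\circ))=0$ for $i\leq n+1$, and then $\Delta_i(P\times J^\circ)=0$ for $i\leq n$. This says that
\[ p^{-1}(J^\circ)\ra P\times J^\circ \]
is $n$-acyclic. These spaces form a pair of fiber bundles over the orbit $J^\circ=H/H_a$, with connected structure group $H_a$ and fibers $p^{-1}(a)\subset P$. Lemma \ref{Acyclic-Lemma}(d) gives the assertion for $a$.

By Lemma \ref{Double-Dual-Lemma} with $U=0$, it follows that $\om{Fr}_S(V')\ra\MC K(S)$ is $n$-acyclic for every admissible $V'$ with $n\leq\kappa(V')-C_2$. A second application of that lemma, with $V'=V-U$, gives the assertion for an arbitrary $a\in J_U$.
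\end{proof}

\begin{corollary}\label{Singular-Corollary}
Suppose that $S$ contains $s$ smooth points. Let $J^{sing}\subset J$ be the set of jets that fail to be injective at every point of $S$. For large $q$,
\[ \Delta_i(P\times J^{sing})=0\quad\mbox{ for }\quad i\leq\kappa(V)-C_2+5s. \]
\end{corollary}
\begin{proof}
The undetermined jets do not contribute when $q$ is large. Let $J_U\subset J^{sing}$ have codimension $c$, and let $\delta$ be as in Lemma \ref{Codimension-Lemma}. By Theorem \ref{Fiber-Theorem} and Lemma \ref{Stratum-Lemma}, the defect groups of $P\times J_U$ vanish for $i\leq\kappa(V)-C_2+2c-\delta$. Now
\[ 2c-\delta\geq(2r-1)\delta+2s\geq(2r+1)s\geq5s.\qedhere \]
\end{proof}

\section{The Discriminant}
In this section we deform the holomorphic map $a$ to an arbitrary continuous one. We show that the locus where it is injective keeps its homology in a range, and that the deformed locus approximates the configuration space.

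\subsection{Perturbations of the Monad}
The space $X$ is the quotient by a compact group of a real algebraic set, namely $\C^2$ or Kronheimer's level set. Sections of $\om{Hom}(\ul\rho_i,\ul\rho_j)$ are equivariant matrix-valued functions on this set. For $t\geq1$ consider the sections of the form $f/(1+|x|^2)^t$, where $f$ is a real-algebraic polynomial map of degree less than $2t$. They form finite-dimensional complex vector spaces that increase with $t$. By the Stone--Weierstrass theorem, their union is dense in the space of continuous sections vanishing at infinity. The invariant polynomials and the equivariant polynomials are finitely generated. Hence, for any $m$, these sections take arbitrary values at any $m+1$ distinct points once $t$ is large.

Let $A_t\ra N(V)$ be the vector bundle whose fiber consists of the maps $\phi\colon\ul V\ra\ul{V\otimes Q\oplus W}$ with all matrix entries of this form. It is a semi-algebraic manifold containing $N(V)$ as the zero section. Put $a_\phi=a+\pi\phi$, where $\pi$ is the orthogonal projection onto $\MC F_0$. A point $x\in X$ is \emph{degenerate} for an element of $A_t$ if $a_\phi(x)$ is not injective. Since $\phi$ is bounded, the degenerate points stay in a compact set, locally uniformly on $A_t$. So the discriminant $\Sigma\subset A_t$, consisting of the elements with a degenerate point, is closed. Its complement $A_t^\circ$ meets the zero section in $M(V)$.

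\begin{proposition}\label{Discriminant-Proposition}
For large $t$ the inclusion $M(V)\ra A_t^\circ$ is $(\kappa(V)-C_2-1)$-acyclic.
\end{proposition}
\begin{proof}
Put $n=\kappa(V)-C_2$ and fix an integer $m\geq\max(n,1)$. Take $t$ so large that evaluation at any $m+1$ points is onto. We use the defect groups of $A_t\ra N(V)$. By (D1) and (D2), it suffices to show that $\Delta_i(\Sigma)=0$ for $i\leq n$.

For a set $S$ of at most $m+1$ points, $s$ of which are smooth, let $\Sigma_S\subset A_t$ be the closed set where all points of $S$ are degenerate. We claim that
\begin{equation}\label{Sigma-S-Eq}
\Delta_i(\Sigma_S)=0\quad\mbox{ for }\quad i\leq n+5s.
\end{equation}
Both $A_t$ and $(P\times J)/H$ are affine bundles over the bundle $\om{Hom}(\MC F_1,\MC F_0)|_S$ on $N(V)$, by taking values at $S$. These projections respect the sections and the degeneracy conditions. By (D2), we may therefore compute $\Delta_*(\Sigma_S)$ using $(P\times J^{sing})/H$ instead. Dividing by a free action preserves the vanishing of relative homology in a range, so \eqref{Sigma-S-Eq} follows from Corollary \ref{Singular-Corollary}.

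Choose a semi-algebraic embedding $\iota\colon X\ra\R^D$ under which any $2m$ distinct points are affinely independent. Let $\wt\Sigma\subset\Sigma\times\R^D$ consist of the pairs $(u,w)$ such that $w$ lies in the convex hull of at most $m$ points $\iota(x)$, with each $x$ degenerate for $u$. The projection $\tau\colon\wt\Sigma\ra\Sigma$ is proper. Filter $\wt\Sigma$ by the number of points needed. The $j$-th stratum maps to the space of $j$-element subsets $S\subset X$, with fiber the product of $\Sigma_S$ and an open $(j-1)$-simplex. Split this stratum according to whether $S$ contains the orbifold point. On each piece the base has dimension $4s$, and the simplex has dimension $j-1\leq s$. It follows from \eqref{Sigma-S-Eq}, (D3) and (D1) that
\begin{equation}\label{Resolution-Eq}
\Delta_i(\wt\Sigma)=0\quad\mbox{ for }\quad i\leq n.
\end{equation}

It remains to compare $\wt\Sigma$ with $\Sigma$. Let $\Sigma'\subset\Sigma$ be the set of elements with more than $m$ degenerate points. Outside $\Sigma'$ the fibers of $\tau$ are simplices. Degeneracy at a given smooth point has real codimension $2(r+1)\geq6$, and the point moves in four dimensions. Degeneracy at the orbifold point has real codimension at least $2$. These conditions are independent at $m+1$ distinct points, in $A_t$ by the choice of $t$ and in $N(V)$ by Lemma \ref{Submersion-Lemma}. Hence $\Sigma'$ and $\tau^{-1}\Sigma'$ have dimension at most
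\[ \dim_\R A_t-2(m+1)+(m-1)=\dim_\R A_t-m-3, \]
and their parts over the zero section have dimension at most $\dim_\R N(V)-m-3$.

Stratify $\Sigma$ compatibly with $\Sigma'$. For a stratum $T$ outside $\Sigma'$, the map $\tau^*\colon\Delta_*(T)\ra\Delta_*(\tau^{-1}T)$ is an isomorphism by proper base change. For $T\subset\Sigma'$ both groups vanish in degrees up to $m+2$. Therefore $\Delta_i(\Sigma)\cong\Delta_i(\wt\Sigma)$ for $i\leq m$, and \eqref{Resolution-Eq} completes the proof.
\end{proof}

\subsection{Comparison with the Configuration Space}
Near infinity, $a$ and the orthogonal projection of $\ul W$ give an isomorphism $\ul V\oplus\ul W\cong\MC F_0$. We use it to extend $\MC F_0$ over $X^+$. Let $A^\circ\ra N(V)$ be the fiber bundle of continuous fiberwise injective maps $\MC F_1\ra\MC F_0$ over $X^+$ that equal the standard inclusion at $\infty$. A compact family of such maps can be deformed to agree with $a$ outside a compact subset of $X$, and then approximated by maps $a_\phi$. Since injectivity is an open condition, the same applies to homotopies, and
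\begin{equation}\label{Colimit-Eq}
\om{colim}_tA_t^\circ\ra A^\circ
\end{equation}
is a weak homotopy equivalence. Taking the cokernel defines a map $A^\circ\ra\MC B(W)$. Its restriction to $M(V)$ is the inclusion into $B(V)$, up to homotopy.

\begin{proposition}\label{Configuration-Proposition}
There is a constant $C_3$ such that $A^\circ\ra B(V)$ is $(\kappa(V)-C_3)$-acyclic.
\end{proposition}
\begin{proof}
If $E$ is the cokernel of an injective map $\MC F_1\ra\MC F_0$, then $E\oplus\MC F_1\cong\MC F_0$. This gives a homotopy between the two composites $A^\circ\ra N(V)\ra\MC K$ and $A^\circ\ra\MC B(W)\ra\MC K$. Let $B'\subset\MC B(W)$ be the preimage of the relevant component of $\MC K$. We compare the homotopy fibers of $A^\circ\ra N(V)$ and $B'\ra\MC K$.

The fiber of $A^\circ$ over a point is the homotopy fiber, over $\MC F_0$, of the map $\MC B(W)\ra\MC B(W\oplus V)$ that adds $\ul V$. We obtain $\MC K$ from $\MC B(W\oplus V)$ by continuing to add copies of the bundles $\ul\rho_i$. Each addition has as homotopy fiber a space of based embeddings of $\ul\rho_i$ in a bundle whose multiplicities are all at least $n_0=\min_iv_i$. This is a space of sections over a $4$-dimensional complex, with fibers a Stiefel manifold or a sphere of connectivity at least $2n_0$. Hence it is $(2n_0-4)$-connected. It follows from \eqref{Multiplicity-Eq} that the map of homotopy fibers is $(2\kappa(V)-O(1))$-connected.

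By Proposition \ref{Quiver-Proposition} and Lemma \ref{Acyclic-Lemma}(b), the map $A^\circ\ra B'$ is $(\kappa(V)-C_3)$-acyclic for a suitable $C_3$. For large $\kappa(V)$ the variety $N(V)$ is connected. So is $A_t^\circ$, because $\Sigma$ has real codimension at least $2$. Therefore $B'$ is connected and equals $B(V)$.
\end{proof}

\section{The Atiyah--Jones Theorem}
We can now assemble the results and return to the moduli spaces of Floer theory.

\subsection{The Main Theorem}

\begin{theorem}\label{Main-Theorem}
Let $\Gamma\subset\om{SU}(2)$ be a nontrivial finite subgroup, let $X$ be $\C^2/\Gamma$ or an ALE space asymptotic to it, and let $W$ be a unitary representation of $\Gamma$ of dimension $r\geq2$. There is a constant $C$ such that, for every admissible $V$, the inclusion $M(V)\ra B(V)$ induces isomorphisms
\[ H_i(M(V);\Z)\cong H_i(B(V);\Z)\quad\mbox{ for }\quad i\leq\kappa(V)-C. \]
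For $X=\C^2/\Gamma$ the constant depends only on $\Gamma$ and $r$. For an ALE space it depends only on $\Gamma$, $r$ and the first Chern class.
\end{theorem}
\begin{proof}
The inclusion factors as $M(V)\ra A^\circ\ra B(V)$. The first map is $(\kappa(V)-C_2-1)$-acyclic by Proposition \ref{Discriminant-Proposition} and \eqref{Colimit-Eq}. The second is $(\kappa(V)-C_3)$-acyclic by Proposition \ref{Configuration-Proposition}. An $n$-acyclic map induces isomorphisms in degrees up to $n-1$. Finally, there are only finitely many $W$ of a given dimension.
\end{proof}

\begin{corollary}\label{Homotopy-Corollary}
Let $r\geq3$. If $X=\C^2/\Gamma$, assume also that every irreducible representation of $\Gamma$ occurs in $W-\lambda V$. Then $\pi_i(M(V))\cong\pi_i(B(V))$ for $i\leq\kappa(V)-C-1$.
\end{corollary}
\begin{proof}
Up to diffeomorphism, $N(V)$ is a symplectic resolution of a normal affine cone. It is therefore simply connected by Takayama's theorem \cite{Takayama03}. Under our hypotheses, degeneracy has complex codimension at least $4$ at a given smooth point and at least $2$ at the orbifold point. Hence the discriminant has real codimension at least $4$ in both $N(V)$ and $A_t$, so $M(V)$ and $A^\circ$ are simply connected. As $\pi_1(\MC K)=0$, the comparison of fibers in Proposition \ref{Configuration-Proposition} shows that $\pi_1(A^\circ)\ra\pi_1(B(V))$ is onto. The result now follows from Theorem \ref{Main-Theorem} and the Whitehead theorem.
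\end{proof}

\subsection{The Binary Polyhedral Spaces}
Consider the trivial $\om{SU}(2)$-bundle over $\ovl Y_\Gamma$, the manifold $Y_\Gamma$ with the reversed orientation. The results for $Y_\Gamma$ follow by reversing time. As in \cite{Helle22}, we write $\alpha$ both for a flat connection and for its critical orbit, and $e_-,e_+$ for the end-point maps.

By the correspondence between instantons on the cylinder and invariant instantons on $S^4$ (see \cite{Austin95} and \cite[Section~4]{Helle22}), the fiber of $e_-\colon\wt{\MC M}_z(\alpha,\beta)\ra\alpha$ is $M(V,\alpha)$ for $X=\C^2/\Gamma$. Here $V$ is the solution of $(2-Q)V=\alpha-\beta$ determined by $z$. The corresponding fiber of $\wt{\MC B}_z(\alpha,\beta)$ is homotopy equivalent to $B(V)$. Comparing dimensions gives
\[ \om{gr}_z(\alpha,\beta)=2d(V)=8\kappa(V). \]

\begin{theorem}\label{Floer-Theorem}
There is a constant $C$, depending only on $\Gamma$, such that the following hold for all $\alpha$, $\beta$ and $z$, in degrees $i\leq\frac18\om{gr}_z(\alpha,\beta)-C$.
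\begin{enumerate}[label=(\alph*)]
\item The inclusion $\wt{\MC M}_z(\alpha,\beta)\ra\wt{\MC B}_z(\alpha,\beta)$ is an isomorphism on $H_i(-;\Z)$. Its target fibers over $\alpha\times\beta$, with fiber homotopy equivalent to a component of $\om{Map}_*(Y_\Gamma,\om{SU}(2))$.
\item The map $(e_-,e_+)\colon\wt{\MC M}_z(\alpha,\beta)\ra\alpha\times\beta$ is an isomorphism on $H_i(-;\Q)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The map $e_-$ is equivariant and $\om{SO}(3)$ acts transitively on $\alpha$. Both spaces are thus fiber bundles over $\alpha$, and the first assertion follows from Theorem \ref{Main-Theorem} applied to the fibers.

A fiber of $(e_-,e_+)$ in $\wt{\MC B}_z(\alpha,\beta)$ consists of the connections with prescribed limits and prescribed holonomy along the line through the base point. It is the classifying space of the group of gauge transformations that are trivial at the two ends and along this line. This group is $\om{Map}_*(\Sigma Y_\Gamma,\om{SU}(2))$, where $\Sigma Y_\Gamma$ is the reduced suspension. Its classifying space is a component of
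\[ \om{Map}_*(\Sigma Y_\Gamma,B\om{SU}(2))\simeq\om{Map}_*(Y_\Gamma,\om{SU}(2)). \]
This proves (a). The component is an $H$-space whose $j$-th rational homotopy group is $\wt H^{3-j}(Y_\Gamma;\Q)$ for $j\geq1$. These groups vanish because $Y_\Gamma$ is a rational homology sphere. The fiber is therefore rationally acyclic, and (b) follows.
\end{proof}

\end{document}
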